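# Cointegration with Arbitrary Roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient tests on cointegrating relationships are invalid when autoregressive roots are close to, but not at, unity (Elliott, 1998). The known remedies give up power, standard critical values, or both. Because cointegration is undefined without unit roots, every remedy must also extend its definition. We show that the problem disappears for one extension, the regression coefficient at frequency zero. A conditional likelihood ratio test on this coefficient is chi-squared uniformly over all Gaussian VARs of a given order, with no restriction on the roots, the cointegrating rank or the initial values. A sandwich version is uniformly valid over all non-explosive VARs with non-Gaussian, unskewed shocks. At exact unit roots both tests are as efficient as Johansen's. Near unit roots they are as efficient as the infeasible test that knows the roots, and in stationary VARs they are based on an estimator equivalent to least squares. Conversely, any extension of cointegration that permits inference without loss must agree with this one up to $o(n^{-1})$.

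## 1 Introduction

In a VAR with a known number of exact unit roots, inference on the cointegrating relationships is routine. The maximum likelihood estimator is mixed normal and efficient, and likelihood ratio tests are chi-squared (Johansen, 1995). Elliott (1998) showed that these tests can be severely oversized when the dominant roots differ from unity by only $O(n^{-1})$, a departure that cannot be reliably detected.

Duffy and Simons (2023; henceforth DS) observed that part of the difficulty is one of definition: once the roots leave unity, one must decide what the cointegrating relationships are. They extend the concept through the decay of the impulse responses, and call the result quasi-cointegration. Their definition requires a known number of roots to be separated from the rest. Their tests require simulated critical values, lose some power, and are justified under local-to-unity asymptotics. They also remark that other extensions are conceivable.

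This leaves a basic question. Can cointegration be extended so that inference is standard and valid *whatever* the roots, while nothing is lost when unit roots are in fact present? We show that it can, and in essentially only one way. The extension is the regression coefficient at frequency zero, which we denote by $B$.

1. **Validity.** Over all Gaussian VARs, a likelihood ratio test on $B$ has the correct size up to a finite-sample error bound that does not involve the parameters (Theorem 3.1). The roots may be stationary, nearly integrated at any rates, repeated, seasonal or explosive, and the series need not be cointegrated at all. Theorem 3.2 gives a counterpart for non-Gaussian shocks.
2. **Efficiency.** Near unit roots, our estimator has the limit law that DS obtain when the true dominant roots are imposed. At exact unit roots this is Johansen's limit law (Theorem 3.3).
3. **Uniqueness.** Any extension admitting an estimator with this property agrees with $B$ up to $o(n^{-1})$. With one common trend, the same holds for any extension admitting a valid confidence set that is as accurate as Johansen's at exact unit roots (Theorem 3.4). Some loss of power is therefore unavoidable for quasi-cointegration.

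The tests rest on a single device. We condition on the state of the VAR at $N$ evenly spaced dates, which cuts the sample into $N$ independent bridges. Their likelihood is a linear exponential family in the coefficients of the inverse spectral density. Since the bridges share one precision matrix, this likelihood is quadratic up to terms of order $N^{-1/2}$, for every value of the parameters. Hypotheses on $B$ are linear restrictions in this family. The conditioning removes the non-standard information about the roots, but it removes asymptotically none of the information about $B$.

Section 2 defines and interprets $B$, and Section 3 gives the main results. Proofs appear in the appendices.

*Notation.* $\|\cdot\|$ is the Euclidean or operator norm, $\|\cdot\|_F$ the Frobenius norm, and $\|\cdot\|_\nu$ the $L^\nu$ norm. Weak convergence is written $\rightsquigarrow$, and MN denotes a mixed normal law. We write $a\lesssim b$ if $a\le cb$ for a constant $c$ that is uniform over the models under discussion. The value of $c$ may change between occurrences.

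## 2 'Cointegration' at frequency zero

### 2.1 Model and assumptions

We observe $y_{1-k},\dots,y_n\in\mathbb R^p$, where
$$
y_t=\mu_t+\sum_{i=1}^k\Phi_iy_{t-i}+\varepsilon_t,\qquad \varepsilon_t=\Upsilon w_t,\qquad t=1,\dots,n. \tag{2.1}
$$
The $w_t$ are i.i.d. with mean zero and variance $I_p$, and $\Sigma=\Upsilon\Upsilon'$ is nonsingular. The term $\mu_t$ is a polynomial in $t$ of degree less than $d\in\{0,1,2\}$, so it is absent, a constant, or a linear trend. The integers $p,k,d$ are fixed and known. The *roots* of $\Phi=(\Phi_1,\dots,\Phi_k)$ are the eigenvalues of its companion matrix $F$.

We consider two classes of models.

**Assumption G.** The $w_t$ are Gaussian and independent of the initial values.

**Assumption NG.** For given $\bar c<\infty$ and $\nu\in(2,3]$:

- **NG1.** Every root has modulus at most $1+\bar c/n$.
- **NG2.** $E\|w_t\|^{2\nu}\le\bar c$, and the variance matrix of $(w_t,\operatorname{vech}w_tw_t')$ has no eigenvalue below $1/\bar c$.
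- **NG3.** $y_t$ is the sum of a polynomial of degree less than $d$ and the solution of (2.1) with $\mu_t=0$ and zero initial values.

NG3 is the initialisation used by DS. Neither assumption bounds $\Phi$, $\Sigma$ or $\Sigma^{-1}$, or restricts the Jordan form of $F$.

Partition $y_t=(y_{1t}',y_{2t}')'$ and $I_p=[E_1,E_2]$ into $r$ and $q=p-r$ components, and let $\Pi=I_p-\sum_i\Phi_i$. The classical cointegrated VAR is the following special case.

**Assumption CV.** There are $q$ roots at unity, the others are strictly inside the unit circle, and $\Pi=\alpha[I_r,-A]$ for some $\alpha$ of rank $r$.

Near such a model, the equation
$$
R\Lambda^k=\sum_{i=1}^k\Phi_iR\Lambda^{k-i},\qquad R=\begin{bmatrix}A\\ I_q\end{bmatrix}, \tag{2.2}
$$
defines smooth functions $A(\Phi)$ and $\Lambda(\Phi)$, where $\Lambda$ carries the $q$ dominant roots (DS, Lemma B.1). The matrix $A(\Phi)$ is the quasi-cointegrating coefficient. We assess efficiency under the following generalisation of the local sequences in DS.

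**Assumption LOC.** NG2 and NG3 hold, and $(\Phi^{(n)},\Sigma_n)\to(\Phi^{(0)},\Sigma)$, where $\Phi^{(0)}$ satisfies CV and $\Sigma$ is nonsingular. Moreover $n\{\Lambda(\Phi^{(n)})-I_q\}\to C$.

Under LOC, a subscript $n$ marks quantities evaluated at $(\Phi^{(n)},\Sigma_n)$, and unmarked model matrices are their limits.

### 2.2 The zero-frequency coefficient

Let $G=\Pi'\Sigma^{-1}\Pi$, and define $B\in\mathbb R^{r\times q}$ by
$$
G_{11}B+G_{12}=0. \tag{2.3}
$$
A solution exists in every VAR, because $G$ is positive semidefinite. It is unique when $\Pi E_1$ has rank $r$. No separation of the roots is required.

**Proposition 2.1.**

(i) *Under CV, $B=A$.*

(ii) *If all roots are strictly inside the unit circle, then $B=f_{12}f_{22}^{-1}$, where $f$ is the spectral density of the VAR at frequency zero.*

(iii) *Choose $\Upsilon=[\Upsilon_1,\Upsilon_2]$ so that $\Upsilon_1$ and $\Pi E_1$ have the same column span. Under CV, the first $r$ shocks have no permanent effect. In case (ii), they have no cumulative effect on $y_{2t}$, and the other $q$ shocks have no cumulative effect on $y_{1t}-By_{2t}$.*

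(iv) *Under LOC, let $\Xi=\sum_ii\Phi_i^{(0)}$ and $\Omega^{-1}=[\alpha,\Xi R]'\Sigma^{-1}[\alpha,\Xi R]$. Then*
$$
n(B_n-A_n)\to-\Omega_{12}\Omega_{22}^{-1}C. \tag{2.4}
$$

By part (iv), $[I_r,-B_n]$ eliminates the near stochastic trends, just as the quasi-cointegrating vectors do. The limit (2.4) is the bias found by Elliott (1998).

**Example 2.1.** Let $y_{1t}=Ay_{2,t-1}+\varepsilon_{1t}$ and $y_{2t}=\lambda y_{2,t-1}+\varepsilon_{2t}$ be scalar. Then $B=A+(1-\lambda)\Sigma_{12}/\Sigma_{22}$. This is the coefficient on $y_{2,t-1}$ in the regression of $y_{1t}$ on $y_{2,t-1}$ and $\Delta y_{2t}$. With Gaussian shocks, the usual $t$ test of it is exact for every $\lambda$. Our results carry this property, asymptotically, to VARs with unrestricted feedback.

### 2.3 Implications for long-run restrictions

Part (iii) shows that $B$ retains the duality between long-run relationships and long-run identifying restrictions. One choice of $\Upsilon$ gives the permanent–transitory decomposition of King, Plosser, Stock and Watson (1991) under CV, and a Blanchard–Quah (1989) restriction on cumulative responses under stationarity.

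Away from unit roots, $A$ and $B$ answer different questions. Like the classical cointegrating coefficient, $B$ is unaffected by the dating of the individual series. By contrast, lagging $y_{1t}$ once changes $A$ to $A\Lambda^{-1}$, a change of the same order as (2.4).

On the other hand, $B$ depends on $\Sigma$, and an economic theory may predict $A$ rather than $B$ (DS, Example 2.3; see also Whiteman, 1984). In that case a test on $A$ is needed, and Theorem 3.4 shows that it must come at a cost.

### 2.4 Connections to the literature

The coefficient $B$ is not new. Zero-frequency regression underlies the estimators of Phillips (1991) and Stock and Watson (1993). Müller and Watson (2018) study a related low-frequency coefficient under varied persistence, using numerically determined confidence sets. Ng and Gospodinov (2026) use cumulative responses to define long-run multipliers in stable systems. The contribution here is the combination of uniform validity, efficiency and uniqueness.

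Earlier responses to Elliott (1998) use stationarity tests (Wright, 2000; Müller and Watson, 2013), less persistent instruments (Magdalinos and Phillips, 2009), Bonferroni-type corrections (Franchi and Johansen, 2017; Hwang and Valdés, 2024), or least favourable distributions (Elliott, Müller and Watson, 2015; DS). None of these retains the efficiency of Johansen's test in general.

Holberg and Ditlevsen (2023), extending Mikusheva (2007), obtain uniformly valid confidence regions for the coefficient matrix of a VAR(1). They allow martingale difference shocks, but exclude higher-order integration and seasonal or explosive roots. Their chi-squared procedures use instruments or lag augmentation, and converge more slowly than rate $n$.

Our method borrows from several sources. Jansson and Moreira (2006) use conditioning to remove a local-to-unity parameter, though they condition on different statistics. Conditioning on a separating set to obtain independence is the coding method of Besag (1974). Gaussian bridges are studied by Levy, Frezza and Krener (1990), and the parametrisation by inverse autocovariances by Cleveland (1972) and Eichler (2006).

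## 3 Estimation and inference

### 3.1 The bridge likelihood

Put $\Psi_0=\Upsilon^{-1}$, $\Psi_i=-\Upsilon^{-1}\Phi_i$ for $1\le i\le k$, and $\Psi_i=0$ otherwise. Define
$$
\Gamma_j=\sum_i\Psi_i'\Psi_{i+j},\qquad \gamma_t=\sum_i\Psi_i'\Upsilon^{-1}\mu_{t+i}.
$$
Then $\Gamma_{-j}=\Gamma_j'$, $\Gamma_j=0$ for $|j|>k$, and $G=\sum_j\Gamma_j$. In a stationary VAR the $\Gamma_j$ are the inverse autocovariances, but they are defined for any roots. Let $\theta$ collect the symmetric matrix $\Gamma_0$, the matrices $\Gamma_1,\dots,\Gamma_k$, and the coefficients of the polynomial $\gamma_t$.

Choose $N$ such that $m=\lfloor n/N\rfloor\ge2k+1$. We call $\mathbf y_b=(y_{bm}',\dots,y_{bm-k+1}')'$, for $b=0,\dots,N$, the *knots*. Let $Y_b$ stack the $y_t$ at the dates $J_b=\{(b-1)m+1,\dots,bm-k\}$, which lie between two knots. Define the following linear functions of $\theta$:
$$
Q(\theta)=[\Gamma_{t-t'}]_{t,t'\in J_1},\qquad g_b(\theta)=\Big[\gamma_t-\sum_{t'\notin J_b}\Gamma_{t-t'}y_{t'}\Big]_{t\in J_b}.
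$$
Under G, conditionally on the knots, the $Y_b$ are independent $\mathrm N[Q^{-1}g_b,Q^{-1}]$ (Lemma A.1). The *bridge loglikelihood* is $\ell=\sum_{b=1}^N\ell_b$, where
$$
\ell_b(\theta)=\tfrac12\log\det Q-\tfrac12(Y_b-Q^{-1}g_b)'Q(Y_b-Q^{-1}g_b).
$$

We maximise $\ell$ over the open convex set on which $Q(\theta)$ is positive definite. This set is larger than the set generated by VARs, and unit root models lie in its interior. The objective is concave and $Q$ is banded. Let $\hat\theta$ be the maximiser, and put $\hat G=\sum_j\hat\Gamma_j$ and $\hat B=-\hat G_{11}^{-1}\hat G_{12}$.

Consider a hypothesis $\mathcal R\theta=0$ consisting of $s$ independent linear restrictions on the $\Gamma_j$. The leading case is $BH=B_0H$, for a known $q\times l$ matrix $H$ of rank $l$. We write this as
$$
(G_{11}B_0+G_{12})H=0, \tag{3.1}
$$
so that $s=rl$. The statistics are
$$
\mathcal{LR}=2\Big[\sup\ell-\sup_{\mathcal R\theta=0}\ell\Big],\qquad
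\mathcal W=(\mathcal R\hat\theta)'\big[\mathcal R\hat{\mathcal I}^{-1}\hat V\hat{\mathcal I}^{-1}\mathcal R'\big]^{-1}\mathcal R\hat\theta,
$$
where $\hat{\mathcal I}=-\nabla^2\ell(\hat\theta)$ and $\hat V=\sum_b\nabla\ell_b(\hat\theta)\nabla\ell_b(\hat\theta)'$. They may be defined arbitrarily when these expressions do not exist.

### 3.2 Uniform validity

**Theorem 3.1.** *For each $\tau\in(0,1)$ there is a constant $c$, depending only on $(p,k,\tau)$, with the following property. For all $N\ge2$ and $m\ge2k+1$, and every model (2.1) satisfying G and $\mathcal R\theta=0$,*
$$
\big|P\{\mathcal{LR}>\chi^2_{s,1-\tau}\}-\tau\big|\le c\,(\log N)^{3/2}N^{-1/2}.
$$

Since $B$ depends on $\Sigma$, fourth moments matter when the shocks are not Gaussian. This is the reason for the sandwich form of $\mathcal W$.

**Theorem 3.2.** *Let $N\to\infty$ with $m\ge2k+1$. Take any sequence of models satisfying NG, and any sequence of true hypotheses with $s$ restrictions. Then $\mathcal W\rightsquigarrow\chi^2_s$ if either*

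(i) *all third moments of $w_t$ vanish; or*

(ii) *$n(1-\rho_n)\to\infty$, where $\rho_n$ is the largest modulus of a root.*

Because the sequence is arbitrary, part (i) gives uniform validity over all models satisfying NG with unskewed shocks, and in particular with symmetric shocks.

Inverting either test of (3.1) gives a confidence set for $BH$ with uniformly correct coverage over the corresponding class. This includes the cases of weak cointegration and spurious regression, where $G_{11}$ is singular or nearly so. No rank pretest is needed. In particular, the classical hypothesis $\Pi[B_0',I_q]'H=0$ implies (3.1) whatever the rank of $\Pi$.

### 3.3 Efficiency

Let $\bar y_{2,t-1}$ be the residual from regressing $y_{2,t-1}$ on the deterministic terms. Under LOC, put $v_t=\alpha'\Sigma^{-1}\varepsilon_t$ and
$$
M_{vz}=n^{-1}\sum_{t=1}^nv_t\bar y_{2,t-1}',\qquad M_{zz}=n^{-2}\sum_{t=1}^n\bar y_{2,t-1}\bar y_{2,t-1}'.
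$$
Let $\bar Z_C$ be the weak limit of $n^{-1/2}\bar y_{2,\lfloor n\cdot\rfloor}$, a correspondingly detrended Ornstein–Uhlenbeck process. Note that $G_{11}=\alpha'\Sigma^{-1}\alpha$.

**Theorem 3.3.** *Let $N\to\infty$ and $N/n\to0$.*

(i) *Under LOC, $n(\hat B-B_n)=G_{11}^{-1}M_{vz}M_{zz}^{-1}+o_p(1)$, and*
$$
n\operatorname{vec}(\hat B-B_n)\rightsquigarrow \mathrm{MN}\Big[0,\ \Big(\int\bar Z_C\bar Z_C'\Big)^{-1}\otimes(\alpha'\Sigma^{-1}\alpha)^{-1}\Big]. \tag{3.2}
$$
*If $B_0=B_n+O(n^{-1})$, then both $\mathcal{LR}$ and $\mathcal W$ for the hypothesis (3.1) equal*
$$
n^2\operatorname{tr}\{(H'M_{zz}^{-1}H)^{-1}H'(\hat B-B_0)'G_{11}(\hat B-B_0)H\}+o_p(1). \tag{3.3}
$$

(ii) *In a fixed model satisfying NG with all roots strictly inside the unit circle, $\hat\Gamma_j$ and $\hat B$ differ by $o_p(n^{-1/2})$ from the values implied by the least squares estimates of $(\Phi,\Sigma)$.*

The law (3.2) is the one that DS (Theorem 3.2(ii)) obtain for the infeasible estimator of $A$ that imposes the true $\Lambda$. At exact unit roots $B=A$, and (3.2) is the limit law of Johansen's estimator. Thus (3.3) has the local power of his test, and the robustness in Theorems 3.1 and 3.2 costs nothing to first order.

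Theorem 3.3 allows skewness. Together with Theorem 3.2(ii), it removes the third moment condition when there is a single dominant root.

**Corollary 3.1.** *Let $q=1$, $N\to\infty$ and $N/n\to0$. Let $(\Phi,\Sigma)$ range over a compact set on which $\Sigma$ is nonsingular and each $\Phi$ either satisfies CV or has all roots strictly inside the unit circle. Under NG2 and NG3, the test of (3.1) based on $\mathcal W$ has asymptotically correct null rejection probability, uniformly over this set.*

### 3.4 Uniqueness

For this section, take Gaussian shocks, $d=0$, zero initial values and a fixed $\Sigma$, with $N$ as in Theorem 3.3. An *extension of cointegration* is any function $\tilde A(\Phi)\in\mathbb R^{r\times q}$ that equals $A$ whenever CV holds. It may depend on $\Sigma$ and need not be continuous.

Fix $\Phi^{(0)}$ satisfying CV. Call a sequence $\{\Phi^{(n)}\}$ *local* if $n(\Phi^{(n)}-\Phi^{(0)})$ converges. Call it a *unit root sequence* if, in addition, its members satisfy CV for large $n$.

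When $q=1$, let $z$ be the $1-\tau/2$ standard normal quantile, and define the benchmark interval
$$
\mathcal C_n^*=\hat B_i\pm zn^{-1}\{(\hat G_{11}^{-1})_{ii}/M_{zz}\}^{1/2}.
$$
Along unit root sequences, it covers true and false values with the same limiting probabilities as Johansen's interval.

**Theorem 3.4.** *Fix an extension $\tilde A$ and a local sequence $\{\Phi^{(n)}\}$. Let $\mathscr S$ consist of this sequence and all unit root sequences.*

(i) *Suppose there is an estimator $\hat A$ such that, along every sequence in $\mathscr S$, the pair $(n(\hat A-\tilde A),M_{zz})$ has the same weak limit as $(n(\hat B-B),M_{zz})$. Then*
$$
n\{\tilde A(\Phi^{(n)})-B(\Phi^{(n)})\}\to0 .
$$

(ii) *Let $q=1$ and $\tau\le0.3$. Suppose there are confidence sets $\mathcal C_n\subset\mathbb R$ such that:*

- (a) *$\liminf P\{\tilde A_i\in\mathcal C_n\}\ge1-\tau$ along every sequence in $\mathscr S$;*
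- (b) *$\limsup\,[P\{a_n\in\mathcal C_n\}-P\{a_n\in\mathcal C_n^*\}]\le0$ along every unit root sequence, for all $a_n$ with $\liminf n|a_n-A_{n,i}|>0$.*

*Then $n\{\tilde A_i(\Phi^{(n)})-B_i(\Phi^{(n)})\}\to0$.*

Part (ii) imposes no invariance, unbiasedness or conditionality on $\mathcal C_n$. By (2.4), its conclusion fails for the quasi-cointegrating coefficient whenever $C\neq0$ and the $i$th entry of $\Omega_{12}$ is nonzero. Every valid procedure for that coefficient is then strictly less powerful than Johansen's against some unit root alternative.

## 4 Conclusion

Whether Elliott's problem can be solved without loss depends on how cointegration is extended beyond unit roots. For the zero-frequency coefficient, a single concave maximisation gives chi-squared inference that is uniformly valid and remains efficient. For any extension that differs from it to first order, validity and full efficiency are incompatible, in the sense of Theorem 3.4.

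We have assumed a finite lag order and i.i.d. shocks. With skewed shocks, uniformity is established only in the cases covered by Theorem 3.2(ii), Theorem 3.3 and Corollary 3.1. The theory allows any $N\to\infty$ with $N/n\to0$, and we have not studied the choice of $N$ in small samples.

## 5 References

Bentkus, V. (2005). A Lyapunov-type bound in $\mathbb R^d$. *Theory of Probability and its Applications* 49.

Besag, J. (1974). Spatial interaction and the statistical analysis of lattice systems. *Journal of the Royal Statistical Society B* 36.

Blanchard, O. J. and D. Quah (1989). The dynamic effects of aggregate demand and supply disturbances. *American Economic Review* 79.

Cleveland, W. S. (1972). The inverse autocorrelations of a time series and their applications. *Technometrics* 14.

Duffy, J. A. and J. R. Simons (2023). Cointegration without unit roots. arXiv:2002.08092, revised April 2023.

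Eichler, M. (2006). Fitting graphical interaction models to multivariate time series. *Proceedings of UAI*; arXiv:1206.6839.

Elliott, G. (1998). On the robustness of cointegration methods when regressors almost have unit roots. *Econometrica* 66.

Elliott, G., U. K. Müller and M. W. Watson (2015). Nearly optimal tests when a nuisance parameter is present under the null hypothesis. *Econometrica* 83.

Franchi, M. and S. Johansen (2017). Improved inference on cointegrating vectors in the presence of a near unit root using adjusted quantiles. *Econometrics* 5.

Holberg, C. and S. Ditlevsen (2023). Uniform inference for cointegrated vector autoregressive processes. arXiv:2306.03632.

Hwang, J. and G. Valdés (2024). Low frequency cointegrating regression with local to unity regressors and unknown form of serial dependence. *Journal of Business & Economic Statistics* 42.

Jansson, M. and M. J. Moreira (2006). Optimal inference in regression models with nearly integrated regressors. *Econometrica* 74.

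Jeganathan, P. (1982). On the asymptotic theory of estimation when the limit of the log-likelihood ratios is mixed normal. *Sankhyā A* 44.

Johansen, S. (1995). *Likelihood-Based Inference in Cointegrated Vector Autoregressive Models*. Oxford University Press.

King, R. G., C. I. Plosser, J. H. Stock and M. W. Watson (1991). Stochastic trends and economic fluctuations. *American Economic Review* 81.

Levy, B. C., R. Frezza and A. J. Krener (1990). Modeling and estimation of discrete-time Gaussian reciprocal processes. *IEEE Transactions on Automatic Control* 35.

Magdalinos, T. and P. C. B. Phillips (2009). Econometric inference in the vicinity of unity. Working paper.

Mikusheva, A. (2007). Uniform inference in autoregressive models. *Econometrica* 75.

Müller, U. K. and M. W. Watson (2013). Low-frequency robust cointegration testing. *Journal of Econometrics* 174.

Müller, U. K. and M. W. Watson (2018). Long-run covariability. *Econometrica* 86.

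Ng, S. and N. Gospodinov (2026). Cross-section estimation of long-run relations using time-compressed data. arXiv:2608.25901.

Ostrovskii, D. M. and F. Bach (2021). Finite-sample analysis of M-estimators using self-concordance. *Electronic Journal of Statistics* 15.

Phillips, P. C. B. (1988). Regression theory for near-integrated time series. *Econometrica* 56.

Phillips, P. C. B. (1991). Spectral regression for cointegrated time series. In *Nonparametric and Semiparametric Methods in Econometrics and Statistics*. Cambridge University Press.

Robbins, H. and D. Siegmund (1970). Boundary crossing probabilities for the Wiener process and sample sums. *Annals of Mathematical Statistics* 41.

Rotar', V. I. (1979). Limit theorems for polylinear forms. *Journal of Multivariate Analysis* 9.

Simchowitz, M., H. Mania, S. Tu, M. I. Jordan and B. Recht (2018). Learning without mixing: towards a sharp analysis of linear system identification. *Proceedings of COLT*.

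Stock, J. H. and M. W. Watson (1993). A simple estimator of cointegrating vectors in higher order integrated systems. *Econometrica* 61.

Whiteman, C. H. (1984). Lucas on the quantity theory: hypothesis testing without theory. *American Economic Review* 74.

Wright, J. H. (2000). Confidence sets for cointegrating coefficients based on stationarity tests. *Journal of Business & Economic Statistics* 18.

# Appendices

## A Representation theory

Let $\theta$ be the true value and $Q=Q(\theta)$. Let $W_b$ stack $w_{(b-1)m+1},\dots,w_{bm}$, and let $\mathcal F_b$ be the information available at date $bm$.

**Lemma A.1.** *$Q$ is positive definite. There is an orthogonal transformation $W_b\mapsto(\xi_b,\zeta_b)$, the same for all $b$ and with $\zeta_b\in\mathbb R^{kp}$, such that*
$$
Y_b=Q^{-1}g_b(\theta)+Q^{-1/2}\xi_b,\qquad \mathbf y_b=F^m\mathbf y_{b-1}+\Delta\zeta_b+\text{(a deterministic term)},
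$$
*where $\Delta$ is nonsingular. Under G, the $\xi_b$ are i.i.d. standard normal and independent of the knots.*

Let $\tilde y_t$ be the entries of $Q^{-1}g_b(\theta)$ for $t\in J_b$, and put $\tilde y_t=y_t$ at knot dates. For a parameter direction $h$, with components $\Gamma_j^h$ and $\gamma_t^h$, define
$$
D_h=Q^{-1/2}Q(h)Q^{-1/2},\qquad a_{h,b}=Q^{-1/2}\Big[\gamma_t^h-\sum_j\Gamma_j^h\tilde y_{t-j}\Big]_{t\in J_b}.
$$
Then $Q(\theta+h)Y_b-g_b(\theta+h)=Q^{1/2}\{(I+D_h)\xi_b-a_{h,b}\}$. Substitution gives $\ell_b(\theta+h)-\ell_b(\theta)=S_b(h)-\psi_b(h)$, where
$$
\begin{aligned}
S_b(h)&=a_{h,b}'\xi_b-\tfrac12(\xi_b'D_h\xi_b-\operatorname{tr}D_h),\\
\psi_b(h)&=\tfrac12\{\operatorname{tr}D_h-\log\det(I+D_h)\}+\tfrac12a_{h,b}'(I+D_h)^{-1}a_{h,b}.
\end{aligned}\tag{A.1}
$$
The score is $S=\sum_bS_b$. The information is $\mathcal I=\sum_b\mathcal I_b$, where $h'\mathcal I_bh=\|a_{h,b}\|^2+\frac12\|D_h\|_F^2$.

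Write $\langle g,h\rangle=g'\mathcal Ih$ and $|h|^2=\langle h,h\rangle$. This is a norm: since $m-k\ge k+1$, $D_h=0$ forces every $\Gamma_j^h=0$, and then $a_{h,1}=0$ forces $\gamma^h=0$. Because $D_h$ is common to all blocks,
$$
\|D_h\|\le\|D_h\|_F\le(2/N)^{1/2}|h|. \tag{A.2}
$$
This inequality is the source of all the uniformity in the paper. It makes $\ell$ self-concordant with a constant of order $N^{-1/2}$ (cf. Ostrovskii and Bach, 2021).

**Lemma A.2.** *The following hold with absolute constants.*

(i) *$\ell$ is concave. If $|h|\le N^{1/2}/4$, then $Q(\theta+h)$ is positive definite and, for all $g$,*
$$
\big|g'\nabla^2\ell(\theta+h)g+|g|^2\big|\lesssim N^{-1/2}|h||g|^2,\qquad 0\le-g'\nabla^2\ell_b(\theta+h)g\lesssim(1+|h|^2)\,g'\mathcal I_bg .
$$

(ii) *Let $h^\circ=\mathcal I^{-1}S$, let $\mathcal N$ be the null space of $\mathcal R$, and let $\varrho=1+|h^\circ|+\operatorname{dist}(\theta,\mathcal N)$, with distances measured in $|\cdot|$. If $\varrho N^{-1/2}$ is sufficiently small, then $\hat\theta$ exists and is unique, and*
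$$
|\hat\theta-\theta-h^\circ|\lesssim\varrho^2N^{-1/2},\qquad \big|\mathcal{LR}-\operatorname{dist}(\theta+h^\circ,\mathcal N)^2\big|\lesssim\varrho^3N^{-1/2}.
$$

*Proof of Lemma A.1.* Let $\boldsymbol\Psi$ be the $mp\times(m-k)p$ matrix with blocks $\Psi_{t-t'}$. It has full column rank because $\Psi_0$ is nonsingular.

An observation dated in $J_b$ enters (2.1) only at dates in block $b$. Hence $W_b$ equals $\boldsymbol\Psi Y_b$ plus an affine function of the two adjacent knots. Direct multiplication gives $\boldsymbol\Psi'\boldsymbol\Psi=Q$ and $\boldsymbol\Psi'W_b=QY_b-g_b(\theta)$.

Put $\xi_b=Q^{-1/2}\boldsymbol\Psi'W_b$ and $\zeta_b=\boldsymbol\Psi_\perp'W_b$, where the columns of $\boldsymbol\Psi_\perp$ are an orthonormal basis of $\ker\boldsymbol\Psi'$. Given $\mathbf y_{b-1}$, the map $(Y_b,\mathbf y_b)\mapsto(\xi_b,\zeta_b)$ is an affine bijection in which $\zeta_b$ does not involve $Y_b$. So $\mathbf y_b$ is an invertible affine function of $\zeta_b$, and its conditional mean follows from (2.1). The knots are therefore functions of $\mathbf y_0$ and the $\zeta_b$, which gives the last claim. ∎

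*Proof of Lemma A.2.* (i) Let $P=(I+D_h)^{-1}$. Differentiating (A.1) twice gives
$$
g'\nabla^2\psi_b(h)g=\tfrac12\|P^{1/2}D_gP^{1/2}\|_F^2+\|P^{1/2}(a_{g,b}-D_gPa_{h,b})\|^2\ge0.
$$
If $|h|\le N^{1/2}/4$, then (A.2) gives $\|D_h\|<\frac12$ and $\|P-I\|\lesssim N^{-1/2}|h|$. It also gives $\sum_b\|D_gPa_{h,b}\|^2\lesssim N^{-1}|g|^2|h|^2$. The first bound follows by the triangle inequality. The second follows from $\|D_gPa_{h,b}\|^2\lesssim\|D_g\|_F^2|h|^2$.

(ii) By part (i) and Taylor's theorem, for $|h|\le N^{1/2}/4$,
$$
\ell(\theta+h)-\ell(\theta)=\tfrac12|h^\circ|^2-\tfrac12|h-h^\circ|^2+O(N^{-1/2}|h|^3). \tag{A.3}
$$
On the sphere $|h|=10\varrho$, this is smaller than its value at $h=0$, and smaller than its value at the shortest $h$ with $\theta+h\in\mathcal N$. By concavity, both suprema are attained inside that sphere, where $\ell$ is strictly concave. Maximising (A.3) gives the bound for $\mathcal{LR}$. The first order condition and part (i) give the bound for $\hat\theta$. ∎

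*Proof of Proposition 2.1.* (i) We have $\Pi E_1=\alpha$ and $\Pi R=0$.

(ii) $G^{-1}$ is proportional to $f$. Apply the partitioned inverse formula.

(iii) Under CV, the limiting impulse response annihilates $\alpha$ (Johansen, 1995, Theorem 4.2). In case (ii), the cumulative response is $\Pi^{-1}\Upsilon$, and $E_2'\Pi^{-1}\Upsilon_1=0$. Since $[I_r,-B]=G_{11}^{-1}(\Pi E_1)'\Sigma^{-1}\Pi$ and $\Upsilon_1'\Sigma^{-1}\Upsilon_2=0$, we also have $[I_r,-B]\Pi^{-1}\Upsilon_2=0$.

(iv) Expanding (2.2) about $\Lambda=I_q$ gives $n\Pi_nR_n\to-\Xi RC$. Hence
$$
n(B_n-A_n)=-nG_{n,11}^{-1}E_1'G_nR_n\to(\alpha'\Sigma^{-1}\alpha)^{-1}\alpha'\Sigma^{-1}\Xi RC .
$$
The matrix $[\alpha,\Xi R]$ is nonsingular by the $I(1)$ condition, which CV implies (Johansen, 1995, Corollary 4.3). The partitioned inverse formula then gives (2.4). ∎

## B Uniform asymptotics

Throughout this appendix NG holds and $N\to\infty$. Constants depend only on $(p,k,\nu,\bar c)$.

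Adding a polynomial of degree less than $d$ to $y_t$ reparametrises each $\ell_b$ linearly and leaves the $\Gamma_j$ unchanged. It therefore does not affect $\hat\Gamma_j$, $\mathcal{LR}$ or $\mathcal W$, and we set the polynomial in NG3 to zero.

For a vector $a$ and a symmetric matrix $M$,
$$
\|a'W_b\|_{2\nu}\lesssim\|a\|,\qquad \|a'W_b+W_b'MW_b-\operatorname{tr}M\|_\nu^2\lesssim\|a\|^2+\|M\|_F^2\lesssim\operatorname{var}(a'W_b+W_b'MW_b). \tag{B.1}
$$
The upper bounds follow by writing each form as a martingale and applying Burkholder's inequality. The lower bound follows from NG2, because the variance equals
$$
\sum_t\operatorname{var}(a_t'w_t+w_t'M_{tt}w_t)+4\sum_{t<t'}\|M_{tt'}\|_F^2 .
$$

Put $x_b=\Delta^{-1}\mathbf y_b$. Then $x_0=0$ and $x_b=Tx_{b-1}+\zeta_b$, where $T=\Delta^{-1}F^m\Delta$. Let $M_x=\sum_{b=1}^NEx_{b-1}x_{b-1}'$. Let $f_b$ stack the $d$ orthonormal polynomials in $b\in\{1,\dots,N\}$ and $M_x^{-1/2}x_{b-1}$. Then $\mathbb F=\sum_bf_bf_b'$ has mean $I$, and we may write
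$$
f_b=Ef_b+\sum_{j<b}P_{b-j}\zeta_j,
$$
where the nonzero block of $P_j$ is $M_x^{-1/2}T^{j-1}$.

**Lemma B.1.**

(i) *$\max_b\|Ef_b\|^2+\sum_{j<N}\|P_j\|_F^2\lesssim N^{-1}$. Hence $\|f_b\|_{2\nu}\lesssim N^{-1/2}$.*

(ii) *$\mathbb F$ and $\mathbb F^{-1}$ are $O_p(1)$.*

(iii) *If $n(1-\rho_n)\to\infty$, then $\mathbb F-I$ and $N^{-1/2}\sum_b(f_b-Ef_b)$ are $o_p(1)$.*

By Lemma A.1, $a_{h,b}=L_hf_b+K_h\zeta_b$, where $L_h$ and $K_h$ are nonrandom, linear in $h$, and the same for all $b$. Thus
$$
E|h|^2=\|L_h\|_F^2+N\|K_h\|_F^2+\tfrac N2\|D_h\|_F^2 .
$$
For the rest of this appendix we use coordinates for $\theta$ that are orthonormal in this norm. We can then write $S_b=U_bf_b+N^{-1/2}\eta_b$, where
$$
h'U_b=\xi_b'L_h,\qquad N^{-1/2}h'\eta_b=\xi_b'K_h\zeta_b-\tfrac12(\xi_b'D_h\xi_b-\operatorname{tr}D_h).
$$
The vectors $\omega_b=(\zeta_b,U_b,\eta_b)$ are i.i.d., centred and of fixed dimension. By (B.1), $\|\omega_b\|_\nu\lesssim1$. Define
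$$
h'\bar{\mathcal I}h=\operatorname{tr}(L_h\mathbb FL_h')+N\|K_h\|_F^2+\tfrac N2\|D_h\|_F^2,\qquad \bar V=\sum_bE[S_bS_b'\mid\mathcal F_{b-1}].
$$

**Lemma B.2.** *$S$, $\bar{\mathcal I}$, $\bar V$, $\bar{\mathcal I}^{-1}$ and $\bar V^{-1}$ are $O_p(1)$. Each of $\mathcal I-\bar{\mathcal I}$, $\hat{\mathcal I}-\bar{\mathcal I}$, $\hat V-\bar V$ and $\hat\theta-\theta-\mathcal I^{-1}S$ is $o_p(1)$.*

**Lemma B.3.** *The weak limits of $(S,\mathbb F)$ along subsequences are unchanged if the $\omega_b$ are replaced by independent Gaussian vectors with the same mean and variance.*

*Proof of Lemma B.1.* Write $\kappa=kp$ and $\sigma_l(a)=\sum_{0\le j<l}\|a'T^j\|^2=\operatorname{var}(a'x_l)$. We first prove the doubling inequality
$$
\sigma_{2l}(a)\lesssim\sigma_l(a),\qquad\kappa\le l\le N. \tag{B.2}
$$
Let $l_0=\lfloor l/\kappa\rfloor$. The eigenvalues of $T^{l_0}$ have modulus at most $e^{\bar c}$. By the Cayley–Hamilton theorem,
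$$
T^{\kappa l_0}=\sum_{i<\kappa}\pi_iT^{il_0},\qquad \sum_i|\pi_i|\le(1+e^{\bar c})^\kappa. \tag{B.3}
$$
The numbers $u_i=(\sum_{il_0\le j<(i+1)l_0}\|a'T^j\|^2)^{1/2}$ therefore satisfy $u_i\lesssim\max(u_{i-1},\dots,u_{i-\kappa})$ for $i\ge\kappa$. Also $u_i^2\le\sigma_l(a)$ for $i<\kappa$. Since $2l\le4\kappa l_0$, (B.2) follows. Iterating it gives $\sigma_N(a)\lesssim(N/l)^c\sigma_l(a)$.

(i) We have $a'M_xa=\sum_{l<N}\sigma_l(a)$. By monotonicity and (B.2), $N\sigma_N(a)\lesssim a'M_xa\le N\sigma_N(a)$. This gives the bound on the $P_j$. The bound on the polynomials is immediate, and the last claim follows from (B.1).

(ii) We combine (B.2) with a block small-ball argument of the kind used by Simchowitz et al. (2018). Fix a large integer $L$. By Markov's inequality, $P\{\|\mathbb F\|>L\}\lesssim L^{-1}$.

Write a unit vector as $u=(u_0,u_1)$, conformably with $f_b$. The deterministic block of $\mathbb F$ is the identity. So if $\|\mathbb F\|\le L$ and $\|u_1\|\le(16L)^{-1/2}$, then
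$$
(u'\mathbb Fu)^{1/2}\ge\|u_0\|-\tfrac14\ge\tfrac12 .
$$

Now fix $u$ with $\|u_1\|\ge(16L)^{-1/2}$, and put $a=M_x^{-1/2}u_1$. Take $L$ consecutive segments of $l=\lfloor N/L\rfloor$ indices, and let $X_j$ be the sum of $(u'f_b)^2$ over the $j$th segment. For $N$ large,
$$
E[X_j\mid\mathcal F_{(j-1)l}]\ge\sum_{i<l}\sigma_i(a)\ge\tfrac l2\,\sigma_{\lfloor l/2\rfloor}(a)\ge2\epsilon_L,\qquad\text{where }\epsilon_L=c^{-1}L^{-c}.
$$
By (B.1) and Minkowski's inequality, the conditional $L^2$ norm of $X_j$ is at most a constant times its conditional mean. The Paley–Zygmund inequality then gives $P\{X_j\ge\epsilon_L\mid\mathcal F_{(j-1)l}\}\ge\pi$, for a constant $\pi>0$. Since $X_j$ is $\mathcal F_{jl}$-measurable,
$$
P\{u'\mathbb Fu<\epsilon_L\}\le(1-\pi)^L .
$$
The set of such $u$ has a net of mesh $\frac12(\epsilon_L/L)^{1/2}$ with at most $cL^c$ points. A union bound gives, for $N$ large,
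$$
P\{\lambda_{\min}(\mathbb F)<\epsilon_L/4\}\lesssim L^{-1}+L^c(1-\pi)^L .
$$
The right side tends to zero as $L\to\infty$.

(iii) Take $l_0=\lfloor\epsilon N\rfloor$ in (B.3). The eigenvalues of $T^{l_0}$ now tend to zero, so $\sum_i|\pi_i|\to0$. By part (i), $\sum_{\kappa l_0<j<N}\|P_j\|_F^2=o(N^{-1})$.

It follows that $\|\operatorname{cov}(f_b,f_{b'})\|$ is $O(N^{-1})$ for all $b,b'$, and uniformly $o(N^{-1})$ when $|b-b'|>\kappa l_0$. Since $\epsilon$ is arbitrary,
$$
N^{-1}\sum_{b,b'}\|\operatorname{cov}(f_b,f_{b'})\|\to0 .
$$
By the upper bound in (B.1), applied to the whole sample, both variances in question are bounded by a multiple of this quantity. ∎

*Proof of Lemma B.2.* The eigenvalues of $\bar{\mathcal I}$ lie between $\min\{1,\lambda_{\min}(\mathbb F)\}$ and $\max\{1,\|\mathbb F\|\}$. Applying (B.1) conditionally on $\mathcal F_{b-1}$ gives $c^{-1}\bar{\mathcal I}\le\bar V\le c\bar{\mathcal I}$. The $S_b$ are martingale differences with $\|S_b\|_\nu\lesssim N^{-1/2}$. With Lemma B.1(ii), this proves the first claim.

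Next,
$$
h'(\mathcal I-\bar{\mathcal I})h=2\sum_bf_b'L_h'K_h\zeta_b+\sum_b(\|K_h\zeta_b\|^2-\|K_h\|_F^2),
$$
which has mean zero and variance $O(N^{-1})$ for unit $h$. Lemma A.2, taken with no restrictions, now gives the claims for $\hat\theta$ and $\hat{\mathcal I}$.

By the von Bahr–Esseen inequality for martingales, $E\|\sum_bS_bS_b'-\bar V\|^{\nu/2}\lesssim N^{1-\nu/2}\to0$. Finally, $E\|\mathcal I_b\|^2\lesssim N^{-2}$, so Lemma A.2(i) gives
$$
\sum_b\|\nabla\ell_b(\hat\theta)-S_b\|^2=O_p(1)\sum_b\|\mathcal I_b\|^2=O_p(N^{-1}).
$$
Hence $\hat V-\bar V=o_p(1)$. ∎

*Proof of Lemma B.3.* We use Lindeberg's method for multilinear forms (cf. Rotar', 1979). Expand $\mathbb F$ in the $\zeta_j$, and let $\mathbb F^\circ$ be the result of replacing each $\zeta_j\zeta_j'$ by $I$. By Lemma B.1(i), $\mathbb F-\mathbb F^\circ$ is a sum of at most $N$ independent centred terms, each with $L^2$ norm $O(N^{-1})$. It is therefore negligible under either law.

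The pair $(S,\mathbb F^\circ)$ is affine in each $\omega_j$. The terms involving $\omega_j$ are
$$
U_jf_j+N^{-1/2}\eta_j+\Big(\sum_{b>j}U_bP_{b-j}\Big)\zeta_j
\qquad\text{and}\qquad
\sum_{b>j}P_{b-j}\zeta_j(f_b-P_{b-j}\zeta_j)',
$$
together with the transpose of the latter. Each product has independent factors, and $\sum_{i<N}\|P_i\|\lesssim1$ by the Cauchy–Schwarz inequality. By Lemma B.1(i) and Burkholder's inequality, these terms have $L^\nu$ norm $O(N^{-1/2})$. This holds whichever of the $\omega_b$ have already been replaced.

Take a test function with three bounded derivatives, and replace the $\omega_j$ one at a time. The Taylor terms of order at most two have the same expectation before and after each replacement. The remainder is $O(N^{-\nu/2})$. The total change is thus $O(N^{1-\nu/2})\to0$. ∎

## C Local asymptotics

Throughout this appendix LOC holds, $N\to\infty$, $m\to\infty$, and the polynomial in NG3 is zero. LOC implies NG1 for a suitable $\bar c$, so Lemma B.2 applies.

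Let $\beta_n=[I_r,-A_n]'$ and $u_t=\beta_n'y_t$, so that $y_t=R_ny_{2t}+E_1u_t$. By DS (Lemma A.1), the impulse response at horizon $j$ is $R_n\Lambda_n^{k-1+j}L_{\mathrm{LU},n}'$ plus a term that decays geometrically, uniformly in $n$. Here $L_{\mathrm{LU},n}\to L_{\mathrm{LU}}$, which has rank $q$ and satisfies $L_{\mathrm{LU}}'\alpha=0$. Consequently
$$
E\|y_t\|^2\lesssim n,\qquad E\|y_t-y_{t'}\|^2\lesssim|t-t'|,\qquad \|\operatorname{var}([u_t]_{t\le n})\|\lesssim1. \tag{C.1}
$$

Let $X_t$ stack $y_{2t}/n$ and the terms $n^{-1/2}(t/n)^j$ for $0\le j<d$. Write $X_{(b)}=X_{(b-1)m}$ and $\mathbb M=\sum_tX_{t-1}X_{t-1}'$. Standard near-integrated limit theory (Phillips, 1988, Lemma 3.1; DS, Lemma C.1) shows that $\mathbb M$ and $\mathbb M^{-1}$ are $O_p(1)$, and that
$$
(M_{vz},M_{zz})\rightsquigarrow\Big(\alpha'\Sigma^{-1}\int(\mathrm d\mathcal E)\bar Z_C',\ \int\bar Z_C\bar Z_C'\Big). \tag{C.2}
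$$
Here $\mathcal E$ is a Brownian motion with variance $\Sigma$, and $\bar Z_C$ is a functional of $L_{\mathrm{LU}}'\mathcal E$. The latter is independent of $\alpha'\Sigma^{-1}\mathcal E$.

For a direction $g$, put $G^g=\sum_j\Gamma_j^g$. Define the $r\times(q+d)$ matrix $\lambda(g)$ by the identity
$$
\lambda(g)X_t=E_1'(\gamma_t^g-G^gR_ny_{2t}).
$$
Its first $q$ columns are $-nE_1'G^gR_n$.

For an $r\times(q+d)$ matrix $\Theta$, with first $q$ columns $\Theta_1$, define the direction $h=h(\Theta)$ by $\Gamma_j^h=0$ for $j\ne0$ and the identity
$$
\gamma_t^h-\Gamma_0^hy_t=\beta_n\Theta X_t+n^{-1}E_2\Theta_1'u_t .
$$
Thus $\Gamma_0^h=-n^{-1}(\beta_n\Theta_1E_2'+E_2\Theta_1'\beta_n')$, and $\lambda(h(\Theta))=\Theta$.

**Lemma C.1.** *For fixed $\Theta$ and $h=h(\Theta)$, we have $|h|=O_p(1)$ and:*

(i) *$\langle h,g\rangle=\operatorname{tr}\{\Theta'G_{11}^{-1}\lambda(g)\mathbb M\}+o_p(1)|g|$, uniformly in $g$;*

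(ii) *$S(h)=\operatorname{tr}\{\Theta'G_{11}^{-1}\sum_tv_tX_{t-1}'\}+o_p(1)$;*

(iii) *$h'\bar Vh=|h|^2+o_p(1)$.*

*Proof.* Let $\tilde X_t$ and $\tilde u_t$ be computed from $\tilde y_t$.

*Step 1: bounds on the bridges.* By Lemma A.1, $\tilde y_t$ is the linear projection of $y_t$ on the two adjacent knots, and $Q^{-1}$ is the variance of the residual. Projection reduces variance, so (C.1) gives
$$
\operatorname{tr}Q^{-1}\lesssim m^2,\qquad\|Q^{-1/2}(I\otimes\beta_n)\|\lesssim1,\qquad E\|\tilde X_t-X_{(b)}\|^2\lesssim(nN)^{-1}\quad(t\in J_b).
$$
The variance matrix of $[\tilde u_t]_{t\in J_b}$ has bounded norm and rank at most $2kp$. Hence $E\sum_{t\in J_b}\|\tilde u_t\|^2\lesssim1$.

Call a bounded vector an *edge vector* if it is supported on the first and last $k$ dates of $J_b$. These dates are within $k$ periods of a knot, so (C.1) gives $\|Q^{-1/2}e\|\lesssim1$ for every edge vector $e$.

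Finally, $\|Q\|\lesssim1$ and $\|Q(g)\|_F^2\ge(m-2k)\|\Gamma_j^g\|_F^2$. By (A.2),
$$
\max_j\|\Gamma_j^g\|\lesssim n^{-1/2}|g|. \tag{C.3}
$$

*Step 2: a predictable approximation.* Let $\iota$ be a vector of $m-k$ ones, and put
$$
a_b^*=Q^{1/2}(\iota\otimes E_1)G_{n,11}^{-1}\Theta X_{(b)} .
$$
This is $\mathcal F_{b-1}$-measurable, and $E\sum_b\|a_b^*\|^2\lesssim1$. We claim that
$$
E\sum_b\|a_{h,b}-a_b^*\|^2+N\|D_h\|_F^2\lesssim N^{-1}+m^{-1}. \tag{C.4}
$$
By Step 1, $\|D_h\|_F\lesssim n^{-1}\|Q^{-1/2}(I\otimes\beta_n)\|\,\|Q^{-1/2}\|_F\lesssim m/n$, which bounds the second term. For the first, write
$$
a_{h,b}=Q^{-1/2}(\iota\otimes\beta_n)\Theta X_{(b)}+Q^{-1/2}\big[\beta_n\Theta(\tilde X_t-X_{(b)})\big]_{t\in J_b}+n^{-1}Q^{-1/2}\big[E_2\Theta_1'\tilde u_t\big]_{t\in J_b}.
$$
By Step 1, the expected squared norms of the last two terms sum over $b$ to $O(N^{-1})$.

Up to edge vectors, $Q(\iota\otimes E_1)G_{n,11}^{-1}$ equals $\iota\otimes[I_r,-B_n]'$. By (2.4), $[I_r,-B_n]'=\beta_n+O(n^{-1})$. The remaining term therefore differs from $a_b^*$ by at most $c(1+m^{3/2}/n)\|X_{(b)}\|$. Since $E\|X_{(b)}\|^2\lesssim n^{-1}$, the expected squares sum to $O(m^{-1}+N^{-2})$. This proves (C.4), and hence $|h|=O_p(1)$.

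*Step 3: part (i).* By (C.4), $\langle h,g\rangle=\sum_ba_b^{*\prime}a_{g,b}+o_p(1)|g|$. The factors $Q^{\pm1/2}$ cancel, leaving
$$
a_b^{*\prime}a_{g,b}=X_{(b)}'\Theta'G_{n,11}^{-1}\sum_{t\in J_b}\Big\{\lambda(g)\tilde X_t-G_{11}^g\tilde u_t-\sum_jE_1'\Gamma_j^g(\tilde y_{t-j}-\tilde y_t)\Big\}.
$$
Both $\sum_t\tilde u_t$ and the telescoping sums $\sum_t(\tilde y_{t-j}-\tilde y_t)$ have $L^2$ norm $O(m^{1/2})$. By (C.3), their total contribution is $|g|\,O_p(Nm^{1/2}/n)=o_p(1)|g|$.

The rest sums to $\operatorname{tr}\{\Theta'G_{n,11}^{-1}\lambda(g)\tilde{\mathbb M}\}$, where
$$
\tilde{\mathbb M}=\sum_b\sum_{t\in J_b}\tilde X_tX_{(b)}'=\mathbb M+o_p(1).
$$
Letting $\Theta$ run through a basis shows that $\|\lambda(g)\|=O_p(1)|g|$. We may therefore replace $\tilde{\mathbb M}$ by $\mathbb M$, and $G_{n,11}$ by $G_{11}$.

*Step 4: parts (ii) and (iii).* By (B.1) and (C.4), the martingale differences $S_b(h)-a_b^{*\prime}\xi_b$ have total variance $o(1)$. Since $\operatorname{var}(a_b^{*\prime}\xi_b\mid\mathcal F_{b-1})=\|a_b^*\|^2$, part (iii) follows.

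Next, $Q^{1/2}\xi_b=\boldsymbol\Psi'W_b$, so
$$
a_b^{*\prime}\xi_b=X_{(b)}'\Theta'G_{n,11}^{-1}\sum_{t\in J_b}\sum_iE_1'\Psi_i'w_{t+i}.
$$
Apart from at most $2k$ terms with bounded coefficients, the double sum is the sum of $E_1'\Pi_n'\Sigma_n^{-1}\varepsilon_t$ over block $b$. Now drop those terms, replace $X_{(b)}$ by $X_{t-1}$, add the dates after $Nm$, and replace the coefficients by their limits. Each step changes the total by a martingale with variance $o(1)$. This proves part (ii). ∎

## D Proofs of theorems

*Proof of Theorem 3.1.* By enlarging $c$, we may assume that $N$ is large. Condition on the knots. By Lemma A.1 and (A.1), $S(h)$ has mean zero and variance $|h|^2$.

With explosive roots, a single block may dominate the score, so we first spread it evenly across blocks. Each $a_{h,b}$ is a linear function of $(\mathbf y_{b-1},\mathbf y_b,1,b)$, with coefficients that do not depend on $b$. The columns of the matrix with rows $a_{h,b}'$ therefore lie in a subspace of $\mathbb R^N$ that has dimension at most $\kappa'=2kp+2$ and does not depend on $h$.

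Choose an orthogonal $N\times N$ matrix taking this subspace into the span of the first $\kappa'$ orthonormal discrete cosine vectors. Every $x$ in that span satisfies $\max_bx_b^2\le2\kappa'\|x\|^2/N$. Apply this matrix to the block index of both $a_{h,b}$ and $\xi_b$. This leaves $S(h)$ and the joint law of the $\xi_b$ unchanged. We may therefore assume that $\|a_{h,b}\|\lesssim N^{-1/2}|h|$ for all $b$ and $h$.

Together with (A.2), this shows that $Z=\mathcal I^{-1/2}S$ has variance $I$ and is a sum of $N$ independent centred vectors, each with third absolute moment $O(N^{-3/2})$. For such sums, Bentkus (2005) bounds the error of the normal approximation over convex sets by a dimensional constant times the sum of the third absolute moments. That error is thus $O(N^{-1/2})$.

In particular, $|h^\circ|=\|Z\|\lesssim(\log N)^{1/2}$ outside an event of probability $O(N^{-1/2})$. Since $\theta\in\mathcal N$, Lemma A.2(ii) gives
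$$
\mathcal{LR}=\|\mathcal PZ\|^2+O\big((\log N)^{3/2}N^{-1/2}\big)
$$
outside that event. Here $\mathcal P$ is an orthogonal projection of rank $s$, determined by the knots.

The sets $\{x:\|\mathcal Px\|^2\le u\}$ are convex, and the $\chi_s^2$ density is bounded near the critical value. This proves the bound conditionally on the knots, with a constant that does not depend on them. Taking expectations completes the proof. ∎

*Proof of Theorem 3.2.* Use the coordinates of Appendix B. Since $\mathcal W$ depends on $\mathcal R$ only through its row space, we may take the rows of $\mathcal R$ to be orthonormal. By Lemma B.2,
$$
\mathcal W=(\mathcal R\bar{\mathcal I}^{-1}S)'\big[\mathcal R\bar{\mathcal I}^{-1}\bar V\bar{\mathcal I}^{-1}\mathcal R'\big]^{-1}\mathcal R\bar{\mathcal I}^{-1}S+o_p(1).
$$
The matrix $\bar{\mathcal I}$ is an affine function of $\mathbb F$. The matrix $\bar V$ is an affine function of $\mathbb F$ and $N^{-1/2}\sum_bf_b$. Both functions have bounded coefficients.

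Pass to a subsequence along which these coefficients and $\mathcal R$ converge, and $(S,\mathbb F,N^{-1/2}\sum_bf_b)$ converges weakly. The limits of $\bar{\mathcal I}$ and $\bar V$ are almost surely nonsingular. It suffices to show that, in the limit, $\bar V$ is a function of $\mathbb F$ and $S\mid\mathbb F\sim\mathrm N[0,\bar V]$.

(i) $U_b$ is linear in $\xi_b$, and so is uncorrelated with $\zeta_b$. Because third moments vanish, $\eta_b$ is uncorrelated with both. Hence $\bar V$ depends on $\mathbb F$ alone.

If the $\omega_b$ are Gaussian, then $\{U_b,\eta_b\}$ is independent of $\{\zeta_b\}$. In that case
$$
E[e^{\mathrm iu'S}\phi(\mathbb F)]=E[e^{-u'\bar Vu/2}\phi(\mathbb F)]
$$
for all $u$ and all bounded continuous $\phi$. This identity passes to the limit. By Lemma B.3, it also holds for the limit in the original model.

(ii) By Lemma B.1(iii), the limits of $\mathbb F$ and $\bar V$ are nonrandom. Since $\sum_bE\|S_b\|^\nu\to0$, the martingale central limit theorem applies. ∎

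*Proof of Theorem 3.3.* (i) By linearity and polarisation, Lemma C.1 extends to random $\Theta=O_p(1)$. Let $h_{ij}$ represent the functional $\lambda_{ij}$, so that $\langle h_{ij},g\rangle=\lambda_{ij}(g)$ for all $g$. Lemma C.1(i) gives
$$
\big|h_{ij}-h(G_{11}e_ie_j'\mathbb M^{-1})\big|=o_p(1). \tag{D.1}
$$
By Lemma B.2, $\lambda_{ij}(\hat\theta-\theta)=S(h_{ij})+o_p(1)$. Lemma C.1(ii) therefore gives
$$
\lambda(\hat\theta-\theta)=\Big(\sum_tv_tX_{t-1}'\Big)\mathbb M^{-1}+o_p(1).
$$
By partitioned regression, the first $q$ columns of the right side are $M_{vz}M_{zz}^{-1}+o_p(1)$. The first $q$ columns of the left side are
$$
n\hat G_{11}(\hat B-B_n)+n(\hat G_{11}-G_{n,11})(B_n-A_n).
$$
By (C.3), $\hat G_{11}-G_{n,11}=O_p(n^{-1/2})$. By (2.4), the second term is then negligible. This proves the expansion of $\hat B$, and (3.2) follows from (C.2).

We turn to the tests. Since $\lambda(h(\Theta))=\Theta$, (D.1) shows that the Gram matrix of the $h_{ij}$ is $\mathbb M^{-1}\otimes G_{11}+o_p(1)$. By Lemma C.1(iii) and Lemma B.2, the sandwich variance of $\operatorname{vec}\lambda(\hat\theta)$ has the same expansion.

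By (C.3), $-n(G_{11}^gB_0+G_{12}^g)$ differs from the first $q$ columns of $\lambda(g)$ by $O(n^{-1/2}|g|)$. So, for the restrictions (3.1) multiplied by $n$, both $\mathcal R\mathcal I^{-1}\mathcal R'$ and the sandwich variance equal
$$
(H'M_{zz}^{-1}H)\otimes G_{11}+o_p(1).
$$
Moreover $\mathcal R\hat\theta=n\operatorname{vec}\{\hat G_{11}(B_0-\hat B)H\}$. This gives (3.3) for $\mathcal W$. Finally, $\mathcal R\theta=O(1)$, so $\operatorname{dist}(\theta,\mathcal N)=O_p(1)$. Lemma A.2(ii) then gives (3.3) for $\mathcal{LR}$.

(ii) Set the polynomial in NG3 to zero. Let $\varphi$ collect $\Phi$, $\Sigma$ and the coefficients of $\mu_t$ as a polynomial in $t/n$. The full Gaussian loglikelihood is $\ell(\theta(\varphi))+\ell^\circ(\varphi)$ plus a constant. Here $\ell^\circ$ sums the $N$ log transition densities of the knots and fewer than $N$ terms for the dates after $Nm$.

Near a stationary point, the coefficients and inverse variances in these densities are bounded uniformly in $m$, as are their first two derivatives. Hence $\nabla\ell^\circ$ at the true value is a martingale of order $O_p(N^{1/2})$, and $\nabla^2\ell^\circ=O_p(N)$ nearby. So $\ell^\circ$ varies by $o_p(1)$ over neighbourhoods of radius $O(n^{-1/2})$.

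On such neighbourhoods, the full loglikelihood has its usual nondegenerate quadratic expansion about the least squares estimator. Therefore $\ell(\theta(\cdot))$ has a local maximiser within $o_p(n^{-1/2})$ of that estimator.

On the stationary region, $\theta(\cdot)$ is injective: the spectral density determines $(\Phi,\Sigma)$, and $\Pi$ is nonsingular. It is also continuous and preserves dimension, so it is an open map. The image of the local maximiser is thus a local maximiser of the concave function $\ell$, and so equals $\hat\theta$. ∎

*Proof of Corollary 3.1.* Take any sequence of null models. Pass to a subsequence along which $(\Phi,\Sigma)$ converges and $n(1-\rho_n)$ converges in $[0,\infty]$. If the latter limit is infinite, apply Theorem 3.2(ii). Otherwise the limiting model satisfies CV with $q=1$, so the dominant root is eventually real and LOC holds. Then (3.3) and (C.2) give the chi-squared limit. ∎

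*Proof of Theorem 3.4.* Every local sequence satisfies LOC. Its loglikelihood ratio against $\Phi^{(0)}$ is $O_p(1)$ under both laws, because $n^{-2}\sum_tE\|y_t\|^2\lesssim1$ under each. All local sequences are therefore mutually contiguous.

For $h\in\mathbb R^{r\times q}$, adding $\alpha hE_2'/n$ to $\Phi_1^{(0)}$ gives a unit root sequence with coefficient $A+h/n$. Its loglikelihood ratio against $\Phi^{(0)}$ is exactly
$$
(h,X_n)_{M_{zz}}-\tfrac12(h,h)_{M_{zz}},\qquad\text{where }(h,g)_M=\operatorname{tr}(h'G_{11}gM). \tag{D.2}
$$
Here $X_n=G_{11}^{-1}M_{vz}M_{zz}^{-1}$ is computed from the residuals at $\Phi^{(0)}$. By Theorem 3.3 and contiguity, $n(\hat B-A)=X_n+o_p(1)$ along every local sequence.

**(i)** This is the equality case of the convolution theorem (cf. Jeganathan, 1982), which we verify directly. Under $\Phi^{(0)}$, take a subsequence along which $(n(\hat A-A),X_n,M_{zz})\rightsquigarrow(\hat X,X,M)$. Given $M$, both $\operatorname{vec}\hat X$ and $\operatorname{vec}X$ are $\mathrm N[0,M^{-1}\otimes G_{11}^{-1}]$.

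By Le Cam's third lemma and the hypothesis on unit root sequences,
$$
E\big[(\hat X-h)\,e^{(h,X)_M-(h,h)_M/2}\,\phi(M)\big]=0
$$
for every $h$, and every bounded $\phi$ with compact support in the positive definite cone. Differentiating at $h=0$ gives $E[\hat X\,(h,X)_M\mid M]=h$. Hence $E[(\hat X,X)_M\mid M]=rq$, and
$$
E[(\hat X-X,\hat X-X)_M\mid M]=rq-2rq+rq=0 .
$$

Thus $n(\hat A-\hat B)=o_p(1)$ under $\Phi^{(0)}$, and by contiguity under $\Phi^{(n)}$. Along the latter sequence, adding the nonrandom matrix $n(B-\tilde A)$ to $n(\hat B-B)$ therefore leaves its weak limit unchanged. That matrix must tend to zero.

**(ii)** Let $\tilde a_n=\tilde A_i(\Phi^{(n)})$ and $u_n=n(\tilde a_n-A_i)$. Suppose that $|u_n|\to\infty$ along a subsequence. Then (b) gives $P\{\tilde a_n\in\mathcal C_n\}\to0$ under $\Phi^{(0)}$. By contiguity the same holds under $\Phi^{(n)}$, contradicting (a). It therefore suffices to consider subsequences along which $u_n$ converges.

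*Reduction to a limiting test.* Put $e^*=G_{11}^{-1}e_i/(G_{11}^{-1})_{ii}$. For $h\in\mathbb R$, consider the unit root sequence with coefficient $A+e^*(u_n+h)/n$. Its $i$th entry is $\tilde a_n+h/n$. By (D.2), its loglikelihood ratio against the sequence with $h=0$ is $hJ_n^{1/2}Z_n-h^2J_n/2$, where
$$
J_n=M_{zz}/(G_{11}^{-1})_{ii},\qquad Z_n=J_n^{1/2}(X_{n,i}-u_n).
$$

Let $\phi_n=\mathbf 1\{\tilde a_n\notin\mathcal C_n\}$ and $\phi_n^*=\mathbf 1\{\tilde a_n\notin\mathcal C_n^*\}$. Under $h=0$, along a further subsequence,
$$
(\phi_n,\phi_n^*,Z_n,J_n)\rightsquigarrow(\phi,\phi^*,Z,J).
$$
Here $Z\sim\mathrm N[0,1]$ is independent of $J>0$, $EJ<\infty$, and $\phi^*=\mathbf 1\{|Z|>z\}$. By Le Cam's third lemma, the limiting difference in rejection probabilities is
$$
\delta(h)=E\big[(\phi-\phi^*)\,e^{hJ^{1/2}Z-h^2J/2}\big].
$$
Condition (a) gives $\delta(0)\le0$. Condition (b) gives $\delta(h)\ge0$ for $h\ne0$.

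*The limiting test equals $\phi^*$.* We use a power-law mixture of alternatives, in the spirit of Robbins and Siegmund (1970). For $\epsilon\in(0,2)$, let
$$
K_\epsilon(x)=\int_0^\infty\{\cosh(hx)e^{-h^2/2}-1\}\,h^{-1-\epsilon}\,\mathrm dh .
$$
This is strictly increasing in $|x|$ and continuous in $\epsilon$.

As $\epsilon\downarrow0$, the tail of the integral drives $K_\epsilon(z)$ to $-\infty$. As $\epsilon\uparrow2$, $K_\epsilon(z)\to+\infty$, because the integrand behaves like $\frac12(z^2-1)h^{1-\epsilon}$ near zero and $\tau\le0.3$ implies $z>1$. Choose $\epsilon$ such that $K_\epsilon(z)=0$. Then
$$
0\le\int_0^\infty\Big\{\frac{\delta(h)+\delta(-h)}2-\delta(0)\Big\}h^{-1-\epsilon}\,\mathrm dh=E\big[(\phi-\phi^*)J^{\epsilon/2}K_\epsilon(Z)\big].
$$
Fubini's theorem applies because $EJ^{\epsilon/2}<\infty$ and $E|\cosh(hZ)e^{-h^2/2}-1|\lesssim\min(1,h^2)$.

Now $K_\epsilon(Z)$ is positive where $\phi^*=1$, and almost surely negative where $\phi^*=0$. The last integrand is therefore nonpositive, and almost surely negative where $\phi\ne\phi^*$. Hence $\phi=\phi^*$ almost surely.

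*Conclusion.* It follows that $\phi_n-\phi_n^*=o_p(1)$ under $h=0$, and by contiguity under $\Phi^{(n)}$. By (a), $\mathcal C_n^*$ then covers $\tilde a_n$ under $\Phi^{(n)}$ with limiting probability at least $1-\tau$.

By Theorem 3.3, that probability equals $P\{|Z+uJ_C^{1/2}|\le z\}$. Here $u=\lim n\{B_i(\Phi^{(n)})-\tilde a_n\}$, and $J_C>0$ is independent of $Z\sim\mathrm N[0,1]$. This is strictly less than $1-\tau$ unless $u=0$. ∎
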